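\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\UU}{{\mathcal U}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[No finite formulas for K\"ahler--Einstein metrics]{There are no finite formulas for the K\"ahler--Einstein metrics of generic hypersurfaces of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that the K\"ahler--Einstein metric of almost every smooth hypersurface of degree $d\ge n+3$ in $\CC P^{n+1}$, $n\ge2$, is differentially transcendental. In particular, it cannot be expressed through algebraic functions, quadratures and solutions of algebraic ordinary differential equations. The same holds for hypersurface sections of any projective manifold of dimension $n+1$. For curves, uniformization does give such an expression.
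\end{abstract}

\maketitle

\section{Introduction}

By the uniformization theorem of Klein, Poincar\'e and Koebe, the hyperbolic metric of an algebraic curve of genus at least two is given by a finite formula. It equals $4|d\varphi|^2/(1-|\varphi|^2)^2$, where $\varphi$ is the ratio of two solutions of a linear differential equation with algebraic coefficients.

In higher dimensions, the place of this metric is taken by the K\"ahler--Einstein metric, which exists on every projective manifold with ample canonical bundle by the theorem of Aubin \cite{Aubin} and Yau \cite{Yau}. Their proofs give no formula. It is a long-standing folklore question whether a formula can be found beyond the locally symmetric case, for example for surfaces of degree five in $\CC P^3$. In the absence of formulas, K\"ahler--Einstein metrics are studied by approximation, see e.g.\ \cite{Don}.

The closest negative result that we know is due to Hulin \cite{Hulin}: a compact K\"ahler--Einstein manifold of negative scalar curvature has no holomorphic isometric embedding into a projective space. This excludes one special kind of rational expression.

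Here we exclude all differentially algebraic expressions for almost every hypersurface of general type, in all degrees and all dimensions $n\ge2$. The proof combines a degeneration to a real Monge--Amp\`ere equation with the monodromy of an integral depending on a parameter.

\subsection{Definitions and the main result}

An analytic function of several real or complex variables is {\em differentially algebraic} if this function and all its partial derivatives generate a field of finite transcendence degree over $\CC$. Algebraic functions have this property. It is preserved by arithmetic operations, differentiation, composition, passage to implicit functions, and integration of closed 1-forms. A function of one variable has it whenever it satisfies a non-trivial polynomial differential equation with differentially algebraic coefficients. For these classical facts see \cite{Ostr}, \cite{Rubel}.

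Let $X$ be a projective manifold of dimension $n$ with ample canonical bundle. Its K\"ahler--Einstein metric $\omega=i\sum g_{j\bar k}\,dx_j\wedge d\bar x_k$ is normalized by $\operatorname{Ric}\omega=-\omega$. In any holomorphic coordinates, the real analytic function $u=\log\det(g_{j\bar k})$ satisfies $\omega=i\partial\bar\partial u$ and
\begin{equation}\label{cma}
\det\Big(\frac{\partial^2u}{\partial x_j\partial\bar x_k}\Big)=e^u .
\end{equation}
We say that the metric {\em has a finite formula} if, on some non-empty open subset of $X$, its coefficients in algebraic local coordinates are differentially algebraic functions of the real and imaginary parts of these coordinates.

\begin{theorem}\label{main}
Let $M$ be a connected projective manifold of dimension $n+1\ge3$, let $L$ be an ample line bundle on $M$ generated by its sections, and let $d\ge n+3$. Then the smooth divisors $X\in|dL|$ whose K\"ahler--Einstein metric has a finite formula lie in a countable union of proper real analytic subsets of the space of all smooth divisors. In particular, they form a set of measure zero and of the first category.
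\end{theorem}

\begin{remark}
1. The bundle $K_M+(n+2)L$ is generated by its sections, so $K_X$ is ample. For $M=\CC P^{n+1}$ and $L=\mathcal O(1)$, the inequality $d\ge n+3$ is exactly the condition that $X$ be of general type.

2. The excluded formulas may contain algebraic, elementary, hypergeometric, Abelian and modular functions, Painlev\'e transcendents, indefinite integrals, inverse functions, and arbitrary constants. Nothing is claimed about infinite series or general definite integrals with parameters.

3. The formula at the beginning of the paper shows that the theorem fails for $n=1$. Products of curves show that particular manifolds of every dimension do have finite formulas. We do not know whether any smooth hypersurface of general type in $\CC P^{n+1}$, $n\ge2$, has one. Our proof does not decide this for an individual equation, such as Fermat's.
\end{remark}

We need a quantitative version of the definition in one variable. An analytic function $f$ on an interval or a plane domain has {\em complexity at most $N$} if the monomials of degree $\le N$ in $f,f',\dots,f^{(N)}$ are linearly dependent over $\CC$. Equivalently, their Wronskian $W_N[f]$ vanishes identically. The function is differentially algebraic exactly when its complexity is finite.

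\begin{lemma}\label{compl}
1. The condition $W_N[f]\equiv0$ is preserved by invertible affine changes of the argument and of the value, by analytic continuation, and by $C^\infty$-limits.

2. Let $f(t,b)$ be analytic on a product of connected manifolds $I\times B$, with $t\in I$ a single variable. Suppose that $f(\cdot,b)$ is differentially algebraic for all $b$ in a non-empty open subset of $B$, or in a segment if $B$ is a domain in $\CC$ and $f$ is holomorphic. Then the complexity of $f(\cdot,b)$ is bounded on all of $B$.
\end{lemma}

\begin{proof}
Affine changes preserve the span of our monomials, and $W_N[f]$ is a universal polynomial in the derivatives of $f$. This gives item 1. In item 2, each set $\{b: W_N[f(\cdot,b)]\equiv0\}$ is a common zero set of analytic functions. By Baire's theorem one of these sets contains an open piece of the given subset or segment, hence it is all of $B$.
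\end{proof}

\section{Two model examples}

\subsection{The Green function of a product of hyperbolic planes}

Let $\HH$ be the plane of curvature $-1$, and $K_t(r)$ its heat kernel at distance $r$. The function
\[
G(r_1,r_2)=\int_0^\infty e^{-2t}K_t(r_1)K_t(r_2)\,dt
\]
is the fundamental solution of $2-\Delta$ on $\HH\times\HH$. It is positive, integrable, and real analytic away from the pole $r_1=r_2=0$.

\begin{prop}\label{green}
The function $r\mapsto G(r,0)$ is not differentially algebraic.
\end{prop}

We shall see that this function has too many branches. As an obstruction to the algebraicity of an integral, such an argument goes back to Newton; see \cite{Vas} for its form in terms of reflections. Here the number of reflections is infinite, and this excludes differential equations too.

We use two standard formulas (see e.g.\ \cite{Chavel}, \cite{Iwaniec}):
\begin{gather*}
K_t(0)=\frac1{2\pi}\int_0^\infty e^{-t(\lambda^2+1/4)}\lambda\tanh(\pi\lambda)\,d\lambda,\\
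\int_0^\infty e^{-t(\kappa^2-1/4)}K_t(r)\,dt=\frac1{2\pi}\int_r^\infty\frac{e^{-\kappa s}\,ds}{\sqrt{2\cosh s-2\cosh r}}\qquad(\kappa,r>0).
\end{gather*}
Put $\kappa(\lambda)=\sqrt{\lambda^2+5/2}$. Then $g(r)=4\pi^2G(r,0)$ is given by
\begin{equation}\label{abel}
g(r)=\int_r^\infty\frac{\Phi(s)\,ds}{\sqrt{4\sinh\frac{s-r}2\sinh\frac{s+r}2}},\qquad
\Phi(s)=\int_0^\infty\lambda\tanh(\pi\lambda)e^{-s\kappa(\lambda)}d\lambda .
\end{equation}

\begin{lemma}\label{branch}
For every $m\ge1$ there are a domain $\Omega^+\subset\CC$, a branch of $g$ in $\Omega^+$, and linearly independent holomorphic functions $f_1,\dots,f_m$ in $\Omega^+$, such that all the sums
\[
g+\sum_{k\in J}f_k,\qquad J\subset\{1,\dots,m\},
\]
are analytic continuations of $g$.
\end{lemma}

\begin{proof}
Put $s_k=-2\pi k$. Expanding $\tanh(\pi\lambda)$ in powers of $e^{-2\pi\lambda}$, we get
\[
\Phi=\Phi_0+2\sum_{k=1}^m(-1)^k\Phi_k+R_m,\qquad
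\Phi_k(s)=\int_0^\infty\lambda e^{-s(\kappa(\lambda)-\lambda)}e^{-(s-s_k)\lambda}d\lambda,
\]
where $R_m$ is holomorphic for $\re s>s_{m+1}$. The part of $\Phi_k$ coming from $\lambda\in[0,2]$ is entire. For $|\lambda|\ge2$ the function $\kappa(\lambda)-\lambda$ is holomorphic and is $O(1/\lambda)$. So $\lambda e^{-s(\kappa(\lambda)-\lambda)}=\lambda+O(1)$ there, locally uniformly in $s$. Rotating the unbounded part of the integration path, we continue $\Phi_k$ along all paths in $\CC\setminus\{s_k\}$, and find that
\begin{equation}\label{pole}
\Phi_k(s)=(s-s_k)^{-2}+O(|s-s_k|^{-1})
\end{equation}
as $s\to s_k$ with bounded $\arg(s-s_k)$. Since $m$ is arbitrary, $\Phi$ continues to the upper half-plane. It is bounded for $\re s\ge1$. Hence (\ref{abel}), taken along horizontal rays, continues $g$ to the strip $0<\im r<1$.

Consider the rectangles
\begin{align*}
\Omega&=\{s_{m+1}<\re r<-1,\ |\im r|<1\},\\
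\Omega'&=\{s_{m+1}<\re s<-\tfrac12,\ |\im s|<3\},
\end{align*}
and let $\Omega^+$ be the upper half of $\Omega$. For $r\in\Omega^+$, replace the path in (\ref{abel}) by the segment from $r$ to $s_*=-1+2i$ followed by a horizontal ray. On this ray $1<\im(s\pm r)<3$ for all $r\in\Omega$, so its contribution is holomorphic in $\Omega$. On $\Omega\times\Omega'$ the kernel of (\ref{abel}) has the form $E(r,s)(s-r)^{-1/2}$, with $E$ holomorphic and nowhere zero. The function $\Phi_0+R_m$ is holomorphic in $\Omega'$. Its integral over the segment is therefore $(s_*-r)^{1/2}$ times a holomorphic function, and is also holomorphic in $\Omega$. Thus, up to a summand holomorphic in $\Omega$, the function $g$ equals $g_1+\dots+g_m$, where
\[
g_k(r)=2(-1)^k\int_r^{s_*}\Phi_k(s)E(r,s)(s-r)^{-1/2}ds .
\]

When $r$ moves along a path in $\Omega\setminus\{s_k\}$, we drag the integration arc by an isotopy with compact support in $\Omega\setminus\{s_k\}$. This continues $g_k$ along the path. For $r$ close to $s_k$ we may assume that the arc first follows the ray from $s_k$ through $r$, up to a fixed distance from $s_k$. The rest of the arc contributes $O(1)$. Since $\int_1^\infty t^{-2}(t-1)^{-1/2}dt=\pi/2$, formula (\ref{pole}) gives
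\[
g_k(r)=\pm\pi E(s_k,s_k)(r-s_k)^{-3/2}+O(|r-s_k|^{-1/2})
\]
as $r\to s_k$ with bounded $\arg(r-s_k)$.

Let $\gamma_k$ be a loop which approaches $s_k$ inside $\Omega^+$, turns once around it, and returns. Let $f_k$ be the increment of $g_k$ along $\gamma_k$. The leading term above changes sign along $\gamma_k$, so $f_k$ is unbounded at $s_k$. It is regular at all $s_j$ with $j\ne k$, $1\le j\le m$. Hence $f_1,\dots,f_m$ are linearly independent. Finally, $\gamma_k$ is contractible in $\Omega\setminus\{s_j\}$ for $j\ne k$. So the product of the loops $\gamma_k$, $k\in J$, adds exactly $\sum_{k\in J}f_k$ to $g$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{green}]
Write $[f]=(f,f',\dots,f^{(N)})$. Suppose that $P([g])=0$ for a polynomial $P$ of degree $p\ge1$. Let $\widetilde P$ be the symmetric $p$-linear form corresponding to the top homogeneous part of $P$. Apply Lemma \ref{branch} with $m=p(N+1)$. All continuations of $g$ satisfy the same equation. Hence for any set $J=\{k_1,\dots,k_p\}$ of distinct indices
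\[
p!\,\widetilde P([f_{k_1}],\dots,[f_{k_p}])=\sum_{I\subset J}(-1)^{p-|I|}P\Big([g]+\sum_{k\in I}[f_k]\Big)=0 .
\]
Divide $f_1,\dots,f_m$ into $p$ groups of $N+1$ functions. At a generic point of $\Omega^+$ the Wronskians of all groups are non-zero, so the vectors $[f_k]$ of each group form a basis of $\CC^{N+1}$. Taking one index from each group in all possible ways, we get $\widetilde P=0$, a contradiction.
\end{proof}

\subsection{The Monge--Amp\`ere equation in a trapezoid}

For functions depending only on $\xi=x+\bar x\in\R^n$, equation (\ref{cma}) becomes
\begin{equation}\label{rma}
\det D^2u=e^u .
\end{equation}
We rely on two known results.

\begin{prop}\label{known}
1 (Cheng and Yau \cite{CY1}, \cite{CY2}). In any bounded convex domain $\Pi\subset\R^n$, equation (\ref{rma}) has a unique smooth convex solution $u_\Pi$ tending to $+\infty$ at the boundary.

2 (a case of Savin's theorem \cite{Savin}). If smooth plurisubharmonic solutions of (\ref{cma}) converge locally uniformly to a smooth plurisubharmonic solution $u$, then they converge locally in $C^\infty$.
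\end{prop}

Savin's theorem concerns a degenerate elliptic equation which is smooth and uniformly elliptic near the 2-jets of one of its smooth solutions. It states that viscosity solutions sufficiently $C^0$-close to this solution in a ball are $C^{2,\alpha}$-close to it in a smaller ball. To get item 2, apply it to (\ref{cma}), with the determinant replaced by zero on matrices which are not positive semidefinite, and then use the Schauder estimates. All these solutions are real analytic by elliptic regularity.

We also use the following {\em comparison principle}. Let $v,U$ be smooth convex functions in $\Pi$ with $\det D^2v\ge e^v$ and $\det D^2U\le e^U$, and let $U\to+\infty$ at the boundary. Then $v\le U$. Indeed, assume that $0\in\Pi$, and put $v_k(\xi)=v(\xi/k)-2n\log k$ for $k>1$. The difference $v_k-U$ attains its maximum, and there $e^{v_k}\le\det D^2v_k\le\det D^2U\le e^U$. It remains to let $k\to1$.

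Consequently $u_\Pi$ decreases when $\Pi$ grows. By uniqueness, an affine transformation of $\Pi$ changes $u_\Pi$ only by the same substitution and an additive constant, and the solution in a product of domains is the sum of the solutions in the factors. For the interval $(0,\pi)$ the solution is the elementary function
\[
b(t)=\log\frac2{\sin^2t}.
\]
So rectangles give elementary functions. Let us tilt one side of a square, and consider the trapezoids
\[
Q_\varepsilon=\{(\sigma,\tau):\ 0<\sigma<\pi,\ 0<\tau<\pi(1+\varepsilon\sigma)\},\qquad\varepsilon\ge0 .
\]

\begin{prop}\label{trap}
There is no $N$ such that, for a sequence of positive $\varepsilon\to0$, the restrictions of $u_{Q_\varepsilon}$ to all segments $\sigma=\mathrm{const}$ have complexity at most $N$.
\end{prop}

We deduce this from Proposition \ref{green} by computing the term of order $\varepsilon^2$ in $u_{Q_\varepsilon}$. Put $l=1+\varepsilon\sigma$ and
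\[
U_\varepsilon=b(\sigma)+b(\tau/l)-2\log l,\qquad \psi_\varepsilon=\varepsilon^{-2}(u_{Q_\varepsilon}-U_\varepsilon).
\]
Let $D=\CC\setminus\{z\in\R:|z|\ge1\}$. Regard $G$ as a function of $q_j=\cosh r_j$, and define a holomorphic function on $D\times D$ by
\begin{equation}\label{stiel}
Z(z_1,z_2)=8\pi^2\int_1^\infty\!\!\int_1^\infty G\,\frac{q_1}{q_1^2-z_1^2}\,\frac{q_2}{q_2^2-z_2^2}\,dq_1dq_2 .
\end{equation}

\begin{lemma}\label{second}
As $\varepsilon\to0$, the functions $\psi_\varepsilon$ converge to $\psi(\sigma,\tau)=Z(i\cot\sigma,i\cot\tau)$ locally in $C^\infty$ on $Q_0$.
\end{lemma}

\begin{proof}
With $t=\tau/l$, and with $b',b''$ evaluated at $t$ unless stated otherwise, the entries of $D^2U_\varepsilon$ are
\[
b''(\sigma)+\frac{\varepsilon^2(t^2b''+2tb'+2)}{l^2},\qquad-\frac{\varepsilon(tb''+b')}{l^2},\qquad\frac{b''}{l^2}.
\]
Since $b''=e^b$ and $2b''-b'^2=4$, we obtain
\[
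\det D^2U_\varepsilon=e^{U_\varepsilon}\big(1+\varepsilon^2l^{-2}\sin^2\sigma\sin^2t\big).
\]
Thus $U_\varepsilon$ is convex, and it tends to $+\infty$ at the boundary. The comparison principle gives $U_\varepsilon\le u_{Q_\varepsilon}\le U_\varepsilon+\log(1+\varepsilon^2)$, so that $0\le\psi_\varepsilon\le1$. By Proposition \ref{known}, $u_{Q_\varepsilon}\to U_0$ locally in $C^\infty$.

Subtracting the logarithms of the equations for $u_{Q_\varepsilon}$ and $U_\varepsilon$, we get
\[
\operatorname{tr}(A_\varepsilon D^2\psi_\varepsilon)-\psi_\varepsilon=-\varepsilon^{-2}\log\big(1+\varepsilon^2l^{-2}\sin^2\sigma\sin^2t\big),
\]
where the matrices $A_\varepsilon=\int_0^1(\theta D^2u_{Q_\varepsilon}+(1-\theta)D^2U_\varepsilon)^{-1}d\theta$ converge smoothly to $(D^2U_0)^{-1}$. By the Schauder estimates, the family $\psi_\varepsilon$ is locally precompact in $C^\infty$. Each of its limits is a bounded solution of
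\begin{equation}\label{lin}
\mathcal L\psi=-2\sin^2\sigma\sin^2\tau,\qquad \mathcal L=\sin^2\!\sigma\,\partial_\sigma^2+\sin^2\!\tau\,\partial_\tau^2-2 .
\end{equation}
The function $1-\log(\sin\sigma\sin\tau)$ is positive, tends to $+\infty$ at $\partial Q_0$, and is sent by $\mathcal L$ to a non-positive function. By the maximum principle, the difference of two bounded solutions lies below every positive multiple of it. So (\ref{lin}) has only one bounded solution.

It remains to check that the function $\psi$ of the lemma is such a solution. It is bounded, since $G$ is integrable and both fractions in (\ref{stiel}) lie in $(0,1]$ for imaginary $z_j$. The substitution $z=i\cot\sigma$ turns $\sin^2\!\sigma\,\partial_\sigma^2$ into $\partial_z(z^2-1)\partial_z$. On radial functions on $\HH$ the Laplacian is $\partial_q(q^2-1)\partial_q$, and the area element is $2\pi\,dq$. Both operators send $(q\mp z)^{-1}$ to $2(\pm qz-1)(q\mp z)^{-3}$, so they agree on $q/(q^2-z^2)$.

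Let $k$ be the product of the two fractions in (\ref{stiel}), considered as a function on $\HH\times\HH$. It is smooth, and both $k$ and $\Delta k$ vanish at infinity. Therefore
\[
\mathcal L\psi=2\int_{\HH\times\HH}G\,(\Delta-2)k=-2k\big|_{q_1=q_2=1}=-2\sin^2\sigma\sin^2\tau .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{trap}]
Suppose that such an $N$ exists. Fix $\sigma$, and put $f_\varepsilon(t)=\psi_\varepsilon(\sigma,lt)$. The function $b+\varepsilon^2f_\varepsilon$ differs from $u_{Q_\varepsilon}(\sigma,lt)$ by a constant, so its complexity is at most $N$. Hence $f_\varepsilon$ satisfies a non-zero polynomial equation of order and degree at most $N$. The coefficients of this equation lie in a fixed finite-dimensional space of functions, spanned by the monomials of degree $\le N$ in $b,\dots,b^{(N)}$. Normalize these equations and pass to a convergent subsequence. By Lemma \ref{second} we get a non-zero equation of the same kind for $\psi(\sigma,\cdot)$. So this function is differentially algebraic.

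As $Z$ is symmetric, $Z(\cdot,z)$ is then differentially algebraic for all imaginary $z$, and by Lemma \ref{compl} for all $z\in D$. By the same lemma, the differences $Z(\cdot,z)-Z(\cdot,z')$, with $z,z'\in D$, have bounded complexity.

We now invert (\ref{stiel}). Since $K_t$ has total mass one, the definition of $G$ shows that $q_2\mapsto G$ is a continuous map from $(1,\infty)$ to $L^1(dq_1)$. This map is also integrable. Hence the Stieltjes inversion formula gives, for each $q_2>1$,
\[
\lim_{\delta\downarrow0}\big(Z(z_1,q_2+i\delta)-Z(z_1,q_2-i\delta)\big)=8\pi^3i\int_1^\infty G\,\frac{q_1\,dq_1}{q_1^2-z_1^2},
\]
locally uniformly in $z_1\in D$. By Lemma \ref{compl} the last integral is differentially algebraic in $z_1$. Since $G$ is analytic in $q_1$, this integral continues across the cut $(1,\infty)$ from either side, and the difference of the two continuations is $\pi iG$.

It follows that $G(\cdot,r_2)$ is differentially algebraic for each $r_2>0$. But $G(r_1,r_2)$, extended evenly in $r_2$, is analytic on $(0,\infty)\times\R$. By Lemma \ref{compl}, $G(\cdot,0)$ is differentially algebraic too, contrary to Proposition \ref{green}.
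\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{Reduction to a uniform bound on complexity}\label{reduction}

Choose a finite morphism $\varpi:M\to\CC P^{n+1}$ with $\varpi^*\mathcal O(1)=L$. Choose affine coordinates $y=(w,x_1,\dots,x_n)$ so that $(1,0,\dots,0)$ is not a critical value of $\varpi$. Let $\UU\subset|dL|$ be the set of smooth divisors which miss the preimage of the infinite point of the $w$-axis. This set is Zariski open and dense, hence connected.

For $X\in\UU$, the functions $x_j$ define a finite map $X\to\CC P^n$. Let $X^\circ\subset X$ be the set where they are finite, non-zero, and form a system of local coordinates. It is Zariski open and dense in the connected manifold $X$, so it is connected. Let $u_X$ be the function $\log\det(g_{j\bar k})$ on $X^\circ$, computed in the coordinates $\log x_j$. We form the Wronskians $W_N[u_X]$ by differentiating along the real local flow
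\begin{equation}\label{flow}
x\mapsto(e^tx_1,e^{-t}x_2,x_3,\dots,x_n),
\end{equation}
and put
\[
\UU_N=\{X\in\UU:\ W_N[u_X]\equiv0\text{ on }X^\circ\}.
\]
If the metric of $X$ has a finite formula, then $u_X$ is differentially algebraic on an open subset of $X^\circ$. Its successive derivatives along (\ref{flow}) are then algebraically dependent. Hence some $W_N[u_X]$ vanishes on this subset, and by analyticity $X\in\UU_N$.

\begin{lemma}\label{analytic}
Each $\UU_N$ is a real analytic subset of $\UU$.
\end{lemma}

\begin{proof}
Near $X_0\in\UU$, identify all divisors with $X_0$ by the normal projection of a real analytic metric on $M$. A real analytic Hermitian metric of positive curvature on $K_M+dL$ gives, by adjunction, reference volume forms and K\"ahler forms on these divisors. With these data, the K\"ahler--Einstein equation for the relative potential is given by a map $C^{k,\alpha}(X_0)\to C^{k-2,\alpha}(X_0)$ which is analytic jointly in the potential and in $X$. Its linearization at a solution is the complex Laplacian minus the identity, which is invertible.

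By the analytic implicit function theorem, the potential depends analytically on $X$ as an element of $C^{k,\alpha}(X_0)$. Taking $k$ large, we see that $W_N[u_X](p)$ is analytic in $X$ near $X_0$, for all points $p$ of a small ball in $X_0^\circ$. Near $X_0$, the set $\UU_N$ is the common zero set of these functions.
\end{proof}

So it is enough to prove that $\UU_N\ne\UU$ for every $N$. We do this by obtaining the functions of Proposition \ref{trap} as limits of the functions $u_X$.

\subsection{Hypersurfaces associated with a polytope}\label{family}

The construction is of the kind used in patchworking and tropical geometry, cf.\ \cite{Mikh}. Let $e_1,\dots,e_n$ be the standard basis of $\Z^n$, and put
\[
a_*=-e_1-\dots-e_n,\qquad A=\{e_1,\dots,e_n,\ e_1+e_2,\ a_*\}.
\]
For real numbers $h_a$, consider the polytope
\[
\Pi=\{\xi\in\R^n:\ \langle a,\xi\rangle<h_a\text{ for all }a\in A\}.
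\]
Given $\delta>0$, we choose the $h_a$ linearly independent over $\Q$, and such that $\Pi$ is a very small perturbation of
\begin{equation}\label{poly}
\{\xi_1,\dots,\xi_n<-1,\quad \xi_1+\xi_2<-3,\quad \xi_1+\dots+\xi_n>-n-1-\delta\}.
\end{equation}
In particular $\Pi$ is bounded, and its closure lies in the open negative orthant.

We divide polynomials of degree $\le d$ in $y$ by $wx_1\cdots x_n$. The resulting Laurent polynomials have exponents $m=(m_0,\dots,m_n)$ in the simplex
\[
m_j\ge-1,\qquad m_0+\dots+m_n\le d-n-1 .
\]
Let $V$ be the set of its vertices. As $d\ge n+3$, this simplex contains $0$ in its interior. It also contains the exponent of $w$ and the set $A$, which we place in the hyperplane $m_0=0$.

For $\hat\xi=(\xi_0,\xi)\in\R^{n+1}$ write $\ell_m(\hat\xi)=\langle m,\hat\xi\rangle-h_m$. Here $h_m=0$ for the exponents of $1$ and $w$. The numbers $h_m$, $m\in V$, are chosen so large that
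\begin{equation}\label{small}
\ell_m<\ell_{a_*}-1\le-1\quad\text{on }\{0\}\times\overline\Pi\qquad(m\in V),
\end{equation}
and so that all the $h_m$, $m\in A\cup V$, are linearly independent over $\Q$. For $T\to+\infty$ put
\[
F_T=w-1-\sum_{m\in A\cup V}\mu_m,\qquad \mu_m=\theta_me^{-Th_m/2}y^m ,
\]
where $\theta_m=1$ for $m\in A$, and $\theta_m=\theta_m(T)\to1$ for $m\in V$. Let $X_T\in|dL|$ be the pull-back of the hypersurface defined by $P_T=wx_1\cdots x_nF_T$. The vertices correspond to the monomials $1,w^d,x_1^d,\dots,x_n^d$ of $P_T$, which define a linear system without base points. By Sard's theorem we can therefore choose the $\theta_m(T)$ so that $X_T$ is smooth. Since $w^d$ occurs in $P_T$, we have $X_T\in\UU$.

With a point $y$ of the torus $(\CC^*)^{n+1}$ we associate
\[
\xi_0=T^{-1}\log|w|^2,\quad\xi_j=T^{-1}\log|x_j|^2,\quad
\nu_0=w\frac{\partial F_T}{\partial w},\quad\nu_j=x_j\frac{\partial F_T}{\partial x_j},
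\]
and $\nu'=(\nu_1,\dots,\nu_n)$. Then $|\mu_m|^2=|\theta_m|^2e^{T\ell_m}$. Let $\Lambda\ge1$ be the greatest modulus of a term of $F_T$ at $y$. From now on, $c$ and $C$ denote positive constants independent of $T$ and $y$.

\begin{lemma}\label{nondeg}
There is $\rho>0$ such that any exponents of $F_T$ whose functions $\ell_m$ differ pairwise by at most $\rho$ at some point are affinely independent. For large $T$, at all zeros of $F_T$ in the torus,
\begin{equation}\label{grad}
|\nu_0|^2+|\nu'|^2\ge c\Lambda^2,\qquad |\hat\xi|\le C(1+T^{-1}\log\Lambda).
\end{equation}
\end{lemma}

\begin{proof}
An affinely dependent set of exponents satisfies a non-trivial integer relation $\sum k_mm=0$, $\sum k_m=0$. It must involve an element of $A\cup V$, so $\sum k_m\ell_m=-\sum k_mh_m$ is a non-zero constant. There are finitely many such sets, and this gives $\rho$.

The vector $(F_T,\nu_0,\nu')$ is the sum of the vectors $(1,m)$ multiplied by the corresponding terms of $F_T$. Those vectors $(1,m)$ for which $\ell_m$ is within $\rho$ of the greatest value are linearly independent. The remaining terms are $O(e^{-\rho T/2}\Lambda)$. This proves the first inequality. The second holds because $0$ is interior to the convex hull of $V$, so that $\max_{m\in V}\ell_m\ge c|\hat\xi|-C$.
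\end{proof}

Let $\Pi'$ be a convex domain with closure in $\Pi$. For $\xi\in\overline{\Pi'}$ and $|w-1|\le1/2$, all the $\mu_m$ tend to zero uniformly. By Rouch\'e's theorem, $F_T$ has exactly one root $w(x)$ in this disc, and $w(x)\to1$. Also $x\to0$. So the graph of $w(x)$ is close to $(1,0,\dots,0)$, and a fixed local inverse of $\varpi$ lifts it to $X_T^\circ$.

On this part of $X_T$ put $x_j=e^{T\zeta_j}$, so that $\xi=\zeta+\bar\zeta$. The function
\[
u_T(\zeta)=u_{X_T}+2n\log T
\]
is $\log\det(g_{j\bar k})$ in the coordinates $\zeta$. It solves (\ref{cma}) in the tube $\{\zeta+\bar\zeta\in\Pi'\}$, is smooth up to its boundary, and is periodic in all imaginary directions.

\subsection{Convergence of the metrics}

\begin{prop}\label{conv}
As $T\to\infty$, the functions $u_T$ converge to $u_\Pi(\zeta+\bar\zeta)$ locally in $C^\infty$ on the tube over $\Pi$.
\end{prop}

Limits of this type were obtained by Zhang \cite{Zhang} for toroidal degenerations, following the work of Tian \cite{Tian} and Ruan \cite{Ruan}; for general stable degenerations see \cite{SSW}. We give a direct proof for our family, which does not require its stable model.

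Call a smooth Lipschitz function $\chi$ on $\R^n$ a {\em barrier} if
\[
D^2\chi\ge c(1+|\xi|)^{-3}\,\mathrm{Id}\ \text{ on }\R^n,\qquad \det D^2\chi>e^\chi\ \text{ on }\overline\Pi .
\]
Barriers approximate $u_\Pi$ uniformly on compact subsets of $\Pi$. Indeed, take the solution in a slightly larger homothetic copy of $\Pi$, and subtract a small constant. Extend it from a compact neighborhood of $\overline\Pi$ by the supremum of its tangent affine functions at the points of this neighborhood. Then mollify, and add a small multiple of $\sqrt{1+|\xi|^2}$.

Fix a barrier $\chi$, and a number $B>1$ with $|\chi|\le(B-1)\sum|\xi_j|+C$. Consider
\[
H=\mu_{a_*}^{-1}\Big(w-1-\sum_{a\in A\setminus\{a_*\}}\mu_a\Big).
\]
All elements of $A\setminus\{a_*\}$ have non-negative coordinates. So $H$ is a polynomial of degree $n+2$ in $y$, divisible by $x_1\cdots x_n$. On the other hand, at the zeros of $F_T$,
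\begin{equation}\label{H}
H=1+\sum_{m\in V}\mu_m/\mu_{a_*}.
\end{equation}
Put $\beta=\frac12(|w|^{1/4}+|w|^{1/2})$, and define a plurisubharmonic function on the torus by
\[
\Psi=\log\beta+\chi(\xi)+\frac BT\log|H|^2-2n\log T .
\]

Let $\eta$ be the residue on $X_T$ of the form $\varpi^*(dw\wedge dx_1\wedge\dots\wedge dx_n/P_T)$. Over the torus,
\[
\eta=\pm\,\nu_0^{-1}\,d\log x_1\wedge\dots\wedge d\log x_n
\]
wherever $\nu_0\ne0$. Since $d\ge n+3$, the forms $\eta$, $w\eta$ and $x_j\eta$ are holomorphic on all of $X_T$. Write $|\eta|^2=i^{n^2}\eta\wedge\bar\eta$ and $\vol=\omega^n/n!$. Let $X_T'$ be the part of $X_T$ over the torus on which $H\ne0$ and $\eta\ne0$. At its points $\varpi$ is a local isomorphism.

\begin{lemma}\label{sub}
For large $T$ we have $(i\partial\bar\partial\Psi)^n/n!\ge e^\Psi|\eta|^2$ on $X'_T$.
\end{lemma}

\begin{proof}
In the coordinates $(\log w,\log x_j)$, the Levi matrix of $\Psi$ is block diagonal with blocks
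\[
\alpha=\frac{|w|^{1/4}}{64(1+|w|^{1/4})^2}\qquad\text{and}\qquad T^{-2}D^2\chi .
\]
The tangent space of $X_T$ is given by $\nu_0\,d\log w+\sum\nu_j\,d\log x_j=0$. Computing the determinant of the restriction to this space, we rewrite the assertion as
\begin{equation}\label{need}
|\nu_0|^2\det D^2\chi+T^2\alpha\,\big\langle\operatorname{adj}(D^2\chi)\,\nu',\bar\nu'\big\rangle\ \ge\ \beta e^\chi|H|^{2B/T},
\end{equation}
where $\operatorname{adj}$ is the adjugate matrix.

Suppose that (\ref{need}) fails at some points, for a sequence $T\to\infty$. Both the determinant and the adjugate of $D^2\chi$ are bounded below by $c(1+|\xi|)^{-3n}$. By (\ref{H}), we have $e^\chi|H|^{2B/T}\le e^{C(1+|\hat\xi|)}$. Using the second inequality (\ref{grad}), we get at our points, for large $T$,
\begin{equation}\label{fail}
|\nu_0|^2+T^2\alpha|\nu'|^2\le C\beta\Lambda^{1/4}.
\end{equation}
Since $|w|\le\Lambda$, we have
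\[
\beta\le\Lambda^{1/2},\qquad \beta/\alpha=32(1+|w|^{1/4})^3\le256\Lambda^{3/4}.
\]
Hence $|\nu'|^2\le CT^{-2}\Lambda$, and the first inequality (\ref{grad}) gives $|\nu_0|^2\ge c\Lambda^2$. Then (\ref{fail}) implies $\Lambda^2\le C\beta\Lambda^{1/4}\le C\Lambda^{3/4}$. So $\Lambda$ is bounded, $|w|$ is bounded away from zero, and $\nu'\to0$.

It follows that $\xi_0\to0$ and $\limsup\ell_a\le0$ for all $a\in A$. After passing to a subsequence, $\xi$ tends to a point $\xi^\infty\in\overline\Pi$, and every $\mu_a$, $a\in A$, has a limit $\mu_a^\infty$. By (\ref{small}) and (\ref{H}), $\mu_m\to0$ for $m\in V$, and $H\to1$. Thus the relation $\nu'\to0$ means that $\sum_{a\in A}\mu_a^\infty a=0$.

A limit $\mu_a^\infty$ can be non-zero only if $\ell_a(0,\xi^\infty)=0$. By Lemma \ref{nondeg}, these exponents $a$ together with $0$ are affinely independent, so the vectors $a$ are linearly independent. Therefore all $\mu_a^\infty$ vanish. Then $w\to1$, $\nu_0\to1$ and $\beta\to1$. The failure of (\ref{need}) now gives $\det D^2\chi\le e^\chi$ at $\xi^\infty$, which is impossible for a barrier.
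\end{proof}

\begin{proof}[Proof of Proposition \ref{conv}]
Fix a large $T$, and consider the positive function $e^\Psi|\eta|^2/\vol$ on $X_T'$. Because of the factor $\beta$, the choice of $B$, and the divisibility of $H$ by $x_1\cdots x_n$, the function $e^\Psi$ extends continuously by zero to the coordinate hyperplanes of $\CC^{n+1}$. At infinity it is $O(|y|)$, while $|\eta|^2/\vol=O(|y|^{-2})$. So our function extends continuously by zero to $X_T\setminus X_T'$, and attains its maximum in $X_T'$.

At a maximum point $0\le i\partial\bar\partial\Psi\le\omega$. By Lemma \ref{sub}, $e^\Psi|\eta|^2\le\vol$ at this point, and therefore everywhere. In the tube over $\Pi'$, the quantities $\beta$, $\nu_0$ and $H$ tend uniformly to $1$, and the density of $|\eta|^2$ in the coordinates $\zeta$ is $T^{2n}|\nu_0|^{-2}$. Hence in this tube
\[
u_T\ge\chi(\xi)-o(1).
\]

On the other hand, $u_T-u_{\Pi'}(\xi)$ is periodic in the imaginary directions, and tends to $-\infty$ at the boundary of the tube. So it attains a maximum, and comparing the determinants there gives
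\[
u_T\le u_{\Pi'}(\xi).
\]
Let $\chi$ approximate $u_\Pi$, and let $\Pi'$ run through homothetic copies of $\Pi$ exhausting it. We get locally uniform convergence $u_T\to u_\Pi$. By Proposition \ref{known} it is smooth.
\end{proof}

\subsection{From the polytope to the trapezoid}

Suppose that $\UU_N=\UU$ for some $N$. In the coordinates $\zeta$, the flow (\ref{flow}) consists of translations along the real vector $e_1-e_2$. By Proposition \ref{conv} and Lemma \ref{compl}, the restrictions of $u_\Pi$ to all segments parallel to $e_1-e_2$ have complexity at most $N$. This holds with the same $N$ for all polytopes $\Pi$ of Subsection \ref{family}.

Write $h_j$ for $h_{e_j}$, and put $h=-h_{a_*}-h_3-\dots-h_n$. The face of $\overline\Pi$ given by $\xi_j=h_j$, $j\ge3$, is the closure of the trapezoid
\[
Q=\{\xi_1<h_1,\quad\xi_2<h_2,\quad h<\xi_1+\xi_2<h_{e_1+e_2}\}.
\]
We claim that the same bound on complexity holds for $u_Q$. For $n=2$ we have $Q=\Pi$. For $n\ge3$ and small $s>0$, substitute $\xi_j=h_j-st_j$ for $j\ge3$. This transforms $\Pi$ into
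\[
\Pi_s=\{(\xi_1,\xi_2)\in Q,\quad t_j>0,\quad\xi_1+\xi_2>h+s(t_3+\dots+t_n)\}.
\]
The domain $\Pi_s$ lies in $Q\times(0,R_s)^{n-2}$ for some $R_s$. It contains any given product $Q'\times(0,R)^{n-2}$ with $\overline{Q'}\subset Q$, once $s$ is small. The solution of (\ref{rma}) in $(0,R)$ is $b(\pi t/R)+2\log(\pi/R)$, which decreases to $\log(2/t^2)$ as $R\to\infty$. By comparison,
\[
u_{\Pi_s}\longrightarrow u_Q(\xi_1,\xi_2)+\sum_{j\ge3}\log(2/t_j^2)\qquad(s\to0)
\]
locally uniformly, and by Proposition \ref{known} smoothly. The claim follows from Lemma \ref{compl}.

The bases of $Q$ are parallel to $e_1-e_2$. By (\ref{poly}), the ratio of their lengths can be made as close to $1+\delta$ as we wish. Write this ratio as $1+\pi\varepsilon$. Then an affine map takes $Q$ to $Q_\varepsilon$, and the segments parallel to $e_1-e_2$ to the segments $\sigma=\mathrm{const}$. Letting $\delta\to0$, we obtain a contradiction with Proposition \ref{trap}.

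So every $\UU_N$ is a proper real analytic subset of the connected manifold $\UU$. By Subsection \ref{reduction}, each smooth divisor whose metric has a finite formula belongs to one of these sets, or to the proper algebraic subset $|dL|\setminus\UU$. This proves Theorem \ref{main}. \qed

\end{document}
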